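# Accurate Product Formulas of Polylogarithmic Length

Claude

*Autonomous unpublished manuscript*

## Abstract

Product formulas approximate the exponential of a sum of operators by a product of exponentials of its terms. Their main theoretical weakness is the cost of high accuracy. The standard formulas of order $p$ have exponentially many factors in $p$, so reaching error $\varepsilon$ costs a factor $\exp\{O(\sqrt{\log(1/\varepsilon)})\}$. This paper shows that the weakness is not intrinsic. We give a two-step construction with real coefficients whose length is polylogarithmic in $1/\varepsilon$. The first step writes the target as a short product of ideal corrections, each generated by a very small perturbation of an explicit formula. The second step implements these corrections recursively, at a much lower order. A Hamiltonian with $\Gamma$ terms and rescaled evolution time $\tau$ can then be simulated by one deterministic product of $O\{\Gamma(1+\tau)\,\mathrm{polylog}(2+\tau/\varepsilon)\}$ exponentials, in every dimension and without ancillas. The dependence on $\varepsilon$ is optimal up to the power of the logarithm. We also construct formulas of classical order $p$ with $p^{O(\log p/\log\log p)}$ stages.

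## 1 Introduction

Product formulas are a basic tool in quantum simulation, geometric integration and statistical physics (Trotter, 1959; Lloyd, 1996; Hairer et al., 2006). Let $H=H_1+\dots+H_\Gamma$, where the $H_\gamma$ are bounded self-adjoint operators with $\sum_\gamma\|H_\gamma\|\le\Lambda$. One seeks real numbers $\alpha_j$ and indices $\gamma_j$ such that

$$
\Big\|\prod_{j=1}^N e^{-\mathrm i\alpha_jH_{\gamma_j}}-e^{-\mathrm iTH}\Big\|\le\varepsilon. \tag{1}
$$

The formula may depend on $\Gamma,\Lambda,T$ and $\varepsilon$, but not on the operators or their dimension. Its cost is $N$. We write $\tau\equiv\Lambda T$.

In this paper, we study how $N$ must grow as $\varepsilon\to0$. Formulas of arbitrary order were constructed by Creutz and Gocksch (1989), Suzuki (1990, 1991) and Yoshida (1990). These recursions multiply the length by three or five in order to gain two orders, so order $p$ costs $\exp\{\Theta(p)\}$ stages. Berry et al. (2007) optimized over the order and obtained

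$$
N=O\Big(\Gamma^2\tau\exp\big\{O\big(\sqrt{\log(\Gamma\tau/\varepsilon)}\big)\big\}\Big). \tag{2}
$$

Later work improved the coefficients at fixed orders and replaced norms by nested commutators (see, e.g., Childs et al., 2021; Blanes et al., 2024). To our knowledge, (2) still gives the best dependence on $\varepsilon$ for problem (1), and no subexponential bound on the number of stages of order $p$ was known.

Polylogarithmic dependence on $\varepsilon$ has been obtained by changing the problem. Linear combinations of unitaries and quantum signal processing use ancillas and controlled operations (Berry et al., 2014, 2015; Low and Chuang, 2017; Low et al., 2019). Classical extrapolation combines measurements from several circuits, and returns expectation values instead of the evolution (Watson and Watkins, 2025). The Solovay–Kitaev theorem gives polylogarithmic length for known matrices, with constants that depend on the dimension (Dawson and Nielsen, 2006). These results leave open whether a product formula alone can be as accurate.

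### 1.1 Problem formulation

We work with an arbitrary basic approximation $\Phi(z)$ to $\exp(zA)$, for instance the first-order product formula. The allowed operations are to evaluate $\Phi$ at real arguments, to invert, and to multiply.

A natural approach is to compute the error of the current formula and append a correction that cancels it. This runs into two problems.

First, Richardson extrapolation expresses the error as a linear combination, whereas we can only multiply. Replacing a sum of small terms by a product creates new errors of second order. One correction therefore only doubles the order.

Second, each correction uses polynomially many copies of the current formula. The costs of the $\log p$ doublings multiply, and the result is $\exp\{O(\log^2p)\}$, which is not polynomial. The construction below deals with both problems.

### 1.2 Main results and contributions

We separate the design of the corrections from their implementation.

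In the design step, we suppose that corrections can be exponentiated exactly. One correction then *squares* the order. Only $O(\log\log p)$ corrections are needed, and the product of their polynomial overheads is still polynomial.

In the implementation step, we use the fact that an error of order $n$ is much more visible at a larger step size. Sampling it there expresses the correction with coefficients that are exponentially small in $n$. Exponentiating the correction becomes an instance of the original problem with a far smaller step, so a far lower order suffices. The resulting recursion has a polynomial solution.

Our contributions are the following.

- For every $k$ and every $0<t\le(2k)^{-C}$, we approximate $\exp(tA)$ with error $t^k$ using at most $(2k)^C$ evaluations of $\Phi^{\pm1}$. Here $C$ is an absolute constant (Theorem 1).
- We solve (1) with $N=O\{\Gamma(1+\tau)\,\mathrm{polylog}(2+\tau/\varepsilon)\}$, improving on (2) (Theorem 2).
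- The coefficients in these two results depend nonlinearly on the step size. When they must be fixed multiples of the step size, we obtain order $p$ with $\exp\{O(\log^2p/\log\log p)\}$ stages (Theorem 3). We do not obtain a polynomial bound in that setting.

Several ingredients are classical. Appending the exponential of the current error is the principle of Fer's (1958) expansion, of defect correction (Stetter, 1978) and of the Solovay–Kitaev recursion. Extrapolation in the number of steps underlies multiproduct formulas (Blanes et al., 1999; Childs and Wiebe, 2012), and Low et al. (2019) showed that it can be well conditioned. We obtain bounded weights by the norming-set argument of Jetter et al. (1999).

### 1.3 Organization and notations

Section 2 constructs the ideal corrections. Section 3 implements them and states the main theorems. Section 4 discusses what remains open. All proofs are given in the Supplementary Materials at the end of the paper.

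Throughout, $\mathcal A$ is a complex unital Banach algebra with $\|1\|=1$, and $\mathbb D$ is the open unit disc. We identify a function that is holomorphic near zero with its Taylor series. We write $F\equiv G\pmod{z^n}$ when the coefficients of $z^0,\dots,z^{n-1}$ agree. Logarithms of series with constant term $1$ are formal logarithms. Finally, $\mathrm{ad}_L(Y)\equiv LY-YL$.

## 2 Methodology conditional on exact corrections

We impose a single condition on the basic approximation.

**Assumption 1:** *The map $\Phi:\mathbb D\to\mathcal A$ is holomorphic, $\Phi(0)=1$, and $\|\Phi(z)-1\|\le1/2$ on $\mathbb D$.*

We call such a map a *method*, and set $A\equiv\Phi'(0)$ and $U(z)\equiv\exp(zA)$. No symmetry or higher-order accuracy is required. A *word* is an expression

$$
W(z)=\prod_{j=1}^N\Phi(a_jz)^{\eta_j},\qquad a_j\in\mathbb R,\quad\eta_j\in\{-1,1\}.
$$

Its *length* is $|W|\equiv N$ and its *duration* is $\ell(W)\equiv\sum_j|a_j|$. Products, inverses and real rescalings of words are words. The coefficients of the words constructed below never depend on $\Phi$ or $\mathcal A$.

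We start from a version of the classical order-raising recursion that has integer coefficients.

**Proposition 1:** *For every integer $\kappa\ge2$, there are a positive integer $D_\kappa$ and a word $F_\kappa$, with positive integer coefficients $a_j$ and $\ell(F_\kappa)\le2^{\kappa^2}$, such that*

$$
F_\kappa(z)\equiv\exp(D_\kappa zA)\pmod{z^\kappa}.
$$

*This holds for every formal series $\Phi(z)=1+zA+\cdots$ over a unital real algebra.*

We fix once and for all $G_0(z)\equiv F_{256}(z/D_{256})$, so that $G_0\equiv U\pmod{z^{256}}$.

Corrections will be described by perturbing words that cancel. A *deformation* is an expression

$$
\Psi(\lambda;z)=\prod_{j=1}^N\Phi\{(1+\lambda b_j)a_jz\}^{\eta_j},\qquad a_j,b_j\in\mathbb R,
$$

such that $\Psi(0;z)=1$ for every method. Its length is $N$, its duration is $\sum_j|a_j|$, and its *speed* is $\max_j|b_j|$. Its *generator* is

$$
X(z)\equiv\partial_\lambda\Psi(0;z).
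$$

The next result says that a deformation is itself a method.

**Proposition 2:** *Under Assumption 1, let $\Psi$ be a deformation with duration at most $\ell$ and speed at most $B$, where $\ell,B>0$. For every complex $z$ with $|z|\le1/(6\ell)$, the map*

$$
\widetilde\Phi(y)\equiv\Psi(y/B;z),\qquad y\in\mathbb D,
$$

*satisfies Assumption 1. Moreover, $X(z)=B\,\widetilde\Phi'(0)$ and $\|X(z)\|\le B/2$.*

Hence computing $\exp\{X(z)\}$ is the original problem for the method $\widetilde\Phi$, with step size $B$. We therefore want deformations of very small speed. They are built from three sets of weights.

**Proposition 3:** *Let $n\ge256$ be an integer and $0<\theta\le1$. Put $q\equiv n^2$ and $\sigma\equiv q^2/\theta$. There exist real weights with the following properties.*

1. *Weights $c_m$, indexed by the integers $4q^2\le m\le16q^4$, with $\sum_m|c_m|\le2$ and $\sum_mc_mf(1/m)=f(0)$ for every polynomial $f$ of degree at most $q$.*
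2. *Weights $d_\nu$, indexed by the integers $|\nu|\le2q^2$, with $\sum_\nu|d_\nu|\le4$ and $\sum_\nu d_\nu e^{\nu x}\equiv x/(e^x-1)\pmod{x^{q+1}}$.*
3. *Weights $w_s$, indexed by $s\in\{i/q^2:i\in\mathbb Z,\ |i|\le q^2\}$, with $\sum_s|w_s|\le\theta^n/8$ and $\sum_sw_s(\sigma s)^r=1/r$ for $n\le r\le q$.*

The first set extrapolates to infinitely many steps. The second turns the derivative of a word into the derivative of its logarithm. The third recovers an error of order $n$ from step sizes up to $\sigma$ times larger, and is the source of the small factor $\theta^n$. Algorithm 1 combines them.

> **Algorithm 1: One ideal correction**
>
> **Input:** deformations $\Psi_0,\dots,\Psi_{j-1}$ (none if $j=0$), an integer $n\ge256$, and $\theta\in(0,1]$.
>
> **Output:** a deformation $\Psi_j$.
>
> 1. Take $\sigma$ and the weights $c_m,d_\nu,w_s$ from Proposition 3.
> 2. For each $m$, form the word
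> $$V_m(z)\equiv\big\{G_0(z)\,\Psi_0(1/m;z)^m\cdots\Psi_{j-1}(1/m;z)^m\big\}^{-1}\,\Phi(z/m)^m.$$
> 3. For each triple $(m,\nu,s)$, put $\beta\equiv c_md_\nu w_s$ and $\zeta\equiv\sigma sz$, and form the block
> $$V_m(\zeta)^{\nu}\;V_m\{(1+\lambda\beta)\zeta\}\;V_m(\zeta)^{-1}\;V_m(\zeta)^{-\nu}.$$
> 4. Let $\Psi_j(\lambda;z)$ be the product of all blocks, in any fixed order.

Let $X_i$ be the generator of $\Psi_i$, and define

$$
G_j\equiv G_0\,e^{X_0}\cdots e^{X_{j-1}},\qquad
L_j\equiv1+|G_0|+\sum_{i<j}|\Psi_i|,\qquad
\ell_j\equiv1+\ell(G_0)+\sum_{i<j}\ell(\Psi_i).
$$

For $j\ge1$, the product $G_j$ contains exact exponentials and is in general not a word.

**Proposition 4:** *Under Assumption 1, suppose that $\Psi_0,\dots,\Psi_{j-1}$ have speed at most $1$ and that $G_j\equiv U\pmod{z^n}$. Then the output of Algorithm 1 is a deformation of speed at most $\theta^n$, and*

$$
G_{j+1}\equiv U\pmod{z^{n^2}},\qquad|\Psi_j|\le n^{30}L_j,\qquad\ell(\Psi_j)\le n^{34}\ell_j/\theta.
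$$

Proposition 4 squares the order at a polynomial overhead. Since $\prod_{i<j}n_i\le n_j$ when $n_{i+1}=n_i^2$, repeating it keeps the length of each deformation polynomial in that deformation's own order. The parameter $\theta$ reduces the speed by $\theta^n$ and increases the duration by only $1/\theta$.

## 3 Accurate product formulas

We now replace the exact exponentials in $G_j$ by words.

### 3.1 Recursive correction

Algorithm 2 gives the full construction.

> **Algorithm 2: The recursively corrected formula**
>
> **Input:** a method $\Phi$, an integer $k\ge1$, and a step size $t$.
>
> **Output:** an approximation to $\exp\{t\Phi'(0)\}$.
>
> 1. Put $n_j\equiv256^{2^j}$ and $J\equiv\min\{j\ge0:n_j\ge8k\}$.
> 2. For $j=0,\dots,J-1$, construct $\Psi_j$ by Algorithm 1, with $n=n_j$ and $\theta=\theta_j\equiv t^{2^{-j-2}}$.
> 3. For each $j<J$, put $\mu_j\equiv2^{-j-2}n_j$, $B_j\equiv t^{\mu_j}$ and $k_j\equiv\lceil2k/\mu_j\rceil$. Let $W_j$ be the output of Algorithm 2 for the method $y\mapsto\Psi_j(y/B_j;t)$, the integer $k_j$ and the step size $B_j$.
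> 4. Return $G_0(t)\,W_0\cdots W_{J-1}$.

The proof shows that $k_j\le k/\sqrt{n_j}$ and $|\Psi_j|=O(n_j^{61})$. If $N(k)$ denotes the length of the output, we therefore have a recursion of the form

$$
N(k)\le O(1)+\sum_jO(n_j^{61})\,N\big(k/\sqrt{n_j}\big).
$$

A sufficiently high power of $k$ dominates this recursion.

**Theorem 1:** *There is an absolute constant $C\ge3$ with the following property. For every integer $k\ge1$ and every $0<t\le(2k)^{-C}$, there are $N\le(2k)^C$, real numbers $a_1,\dots,a_N\in(-1,1)$ and signs $\eta_1,\dots,\eta_N$ such that every $\Phi$ satisfying Assumption 1 obeys*

$$
\Big\|\prod_{j=1}^N\Phi(a_j)^{\eta_j}-\exp\{t\Phi'(0)\}\Big\|\le t^k.
$$

The admissible step size is only polynomially small in $k$. This matters for long evolutions, where the number of steps multiplies the length.

**Remark 1:** The formula runs backwards as well as forwards. Negative coefficients are already unavoidable for classical real splittings of order above two (Sheng, 1989; Suzuki, 1991).

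### 3.2 Hamiltonian simulation

Applying Theorem 1 to the first-order product formula gives the main result.

**Theorem 2:** *Let $\Gamma\ge1$, let $\Lambda,T,\varepsilon>0$, and put $\tau=\Lambda T$. There is a product formula, depending only on these four numbers, that satisfies (1) for all bounded self-adjoint $H_1,\dots,H_\Gamma$ with $\sum_\gamma\|H_\gamma\|\le\Lambda$, on any Hilbert space. Its coefficients are real, $|\alpha_j|\le1/(3\Lambda)$, and*

$$
N\le\Gamma\,(1+3\tau)\,\big\{4+2\log_2(2+3\tau/\varepsilon)\big\}^{2C}.
$$

Theorem 2 replaces the factor $\exp\{O(\sqrt{\log(\tau/\varepsilon)})\}$ in (2) by a fixed power of the logarithm. The formula is one deterministic unitary. It uses no ancillas, controlled evolutions, measurements or postprocessing.

**Remark 2:** Some power of the logarithm is necessary, by the path argument of Berry et al. (2014). Let $H$ be the spin operator $J_x$ in dimension $d+1$. It is the adjacency matrix of a weighted path with $d$ edges, whose weights are at most $d/2$. Split it into odd and even edges, and take $\Lambda=d$ and $T=1/d$, so that $\tau=1$. Each exponential moves amplitude by at most one site. A product of fewer than $d$ exponentials therefore has a zero corner entry. The corner entry of $e^{-\mathrm iTH}$ has modulus $\sin^d\{1/(2d)\}\ge(3d)^{-d}$. Hence $N=\Omega\{\log(1/\varepsilon)/\log\log(1/\varepsilon)\}$.

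### 3.3 Formulas with fixed coefficients

In numerical analysis, a composition has *order* $p$ if it is a fixed word $W$ with $W\equiv U\pmod{z^{p+1}}$. The formulas of Theorem 1 are not of this form, because their coefficients depend on $t$ through $\theta_j$ and $B_j$. A related construction gives the following bound.

**Theorem 3:** *There is an absolute constant $C'$ such that, for every $p\ge3$, there is a word $W$ with*

$$
|W|\le\exp\Big(\frac{C'\log^2p}{\log\log p}\Big)\qquad\text{and}\qquad W\equiv U\pmod{z^{p+1}}
$$

*for every formal series $\Phi(z)=1+zA+\cdots$ over a unital real algebra.*

Taking $\Phi(z)=e^{zA_1}\cdots e^{zA_\Gamma}$ gives a real splitting of order $p$ with $\Gamma|W|$ exponentials. Thus the number of exponentials need not grow exponentially with the order, although the number of order conditions does.

## 4 Discussion

We have shown that product formulas can reach error $\varepsilon$ at a cost that is polylogarithmic in $1/\varepsilon$, uniformly in the dimension. The construction first designs a few ideal corrections, each of which squares the order. It then realizes each correction as the same problem at a much smaller step size.

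The result concerns growth rates. We made no attempt to optimize $C$, and the value given by the proof is far too large for practical use. Finding the best power of the logarithm is an open problem. It also remains open whether classical order $p$, with fixed coefficients, can be reached with polynomially many stages. Finally, our bounds involve the norms of the terms. It would be useful to combine them with the commutator bounds of Childs et al. (2021).

## Supplementary Materials

### S.1 Proof of Proposition 1

Set $F_2\equiv\Phi$ and $D_2\equiv1$. For $r\ge2$, define

$$
F_{r+1}(z)\equiv F_r(z)^{2^r}F_r(2z)^{-1},\qquad D_{r+1}\equiv(2^r-2)D_r.
$$

Suppose that $F_r(z)\equiv\exp(D_rzA)+z^rE\pmod{z^{r+1}}$ for some element $E$. Modulo $z^{r+1}$, the two factors of $F_{r+1}$ are

$$
\exp(2^rD_rzA)+2^rz^rE\qquad\text{and}\qquad\exp(-2D_rzA)-2^rz^rE.
$$

Their product is $\exp(D_{r+1}zA)$ modulo $z^{r+1}$, which proves the congruence by induction.

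All coefficients are powers of two. Also $\ell(F_{r+1})=(2^r+2)\ell(F_r)\le2^{r+1}\ell(F_r)$, so $\ell(F_\kappa)\le2^{\kappa^2}$. ∎

### S.2 Proof of Proposition 2

By Assumption 1 and the Neumann series, $\Phi(z)$ is invertible and $\|\Phi(z)^{-1}-1\|\le1$ on $\mathbb D$. The Schwarz lemma, applied after composing with linear functionals, gives

$$
\|\Phi(z)^{\pm1}-1\|\le|z|,\qquad\|\Phi'(0)\|\le1/2.
$$

Consequently, for all $\zeta_1,\dots,\zeta_N\in\mathbb D$,

$$
\Big\|\prod_j\Phi(\zeta_j)^{\eta_j}-1\Big\|\le\exp\Big(\sum_j|\zeta_j|\Big)-1. \tag{S1}
$$

For $y\in\mathbb D$, the arguments of $\Phi$ in $\Psi(y/B;z)$ satisfy

$$
\sum_j|(1+yb_j/B)a_jz|\le2\ell|z|\le1/3. \tag{S2}
$$

Hence $\widetilde\Phi$ is holomorphic on $\mathbb D$, $\widetilde\Phi(0)=1$, and $\|\widetilde\Phi(y)-1\|\le e^{1/3}-1<1/2$. The chain rule gives $X(z)=B\widetilde\Phi'(0)$. Since $\widetilde\Phi$ is a method, $\|\widetilde\Phi'(0)\|\le1/2$. ∎

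### S.3 Proof of Proposition 3

We use Markov's inequality: a real polynomial $f$ of degree at most $q$ on a compact interval $I$ satisfies

$$
\|f'\|_I\le\frac{2q^2}{|I|}\|f\|_I,
$$

where $\|\cdot\|_I$ is the supremum norm and $|I|$ is the length of $I$.

Let $\mathcal N\subset I$ be finite, with every point of $I$ within $|I|/(4q^2)$ of $\mathcal N$. Then $\|f\|_I\le\max_{\mathcal N}|f|+\|f\|_I/2$, so $\|f\|_I\le2\max_{\mathcal N}|f|$. The Hahn–Banach theorem now gives the following fact.

> If a linear functional $\mathcal L$ on a space of polynomials of degree at most $q$ satisfies $|\mathcal Lf|\le K\|f\|_I$, then $\mathcal Lf=\sum_{s\in\mathcal N}u_sf(s)$ on that space, for real weights with $\sum_s|u_s|\le2K$.

*Part 1.* Put $m_0\equiv4q^2$. Take $I=[0,1/m_0]$ and $\mathcal N=\{1/m:m_0\le m\le m_0^2\}$. Every point of $I$ is within $1/m_0^2=|I|/(4q^2)$ of $\mathcal N$. Apply the fact to $\mathcal Lf=f(0)$, with $K=1$.

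*Part 2.* Write $x/(e^x-1)=\sum_r\psi_rx^r$. The $\psi_r$ are the Bernoulli numbers divided by $r!$, and $|\psi_r|\le1$. Take $I=[-2q^2,2q^2]$, $\mathcal N=I\cap\mathbb Z$, and

$$
\mathcal Lf=\sum_{r=0}^q\psi_rf^{(r)}(0).
$$

Markov's inequality gives $\|f^{(r)}\|_I\le2^{-r}\|f\|_I$, so we may take $K=2$. The resulting weights satisfy $\sum_\nu d_\nu\nu^r=r!\,\psi_r$ for $0\le r\le q$. This is the required congruence.

*Part 3.* Take $I=[-1,1]$ with the stated grid, whose spacing is $1/q^2$. On the span of $s^n,\dots,s^q$, define

$$
\mathcal Lf=\int_0^{1/\sigma}f(s)\,\frac{ds}{s}.
$$

Taylor's theorem and Markov's inequality give $|f(s)|\le q^{2n}|s|^n\|f\|_I/n!$. We may therefore take

$$
K=\frac{(q^2/\sigma)^n}{n\cdot n!}\le\frac{\theta^n}{16}.
$$

Since $\mathcal L(s^r)=\sigma^{-r}/r$, the resulting weights have the stated properties. ∎

By linearity, these identities also hold for polynomials with coefficients in any real algebra.

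### S.4 Proof of Proposition 4

Put $q=n^2$ and $R\equiv\log(G_j^{-1}U)$. By hypothesis, $R(z)=\sum_{r\ge n}R_rz^r$. We show that $X_j\equiv R\pmod{z^{q+1}}$.

**Step 1: extrapolation in $m$.** Let $\mathcal P$ be the algebra of series in $z$ whose coefficient of $z^r$ is a polynomial in $h$ of degree at most $r$. It is closed under formal exponentials, logarithms and inverses, for series with the appropriate constant term $0$ or $1$.

For $i<j$, both $\Psi_i(h;z)$ and $\log\Psi_i(h;z)$ belong to $\mathcal P$. The logarithm vanishes at $h=0$, and its derivative in $h$ there is $X_i(z)$. Thus $h^{-1}\log\Psi_i(h;z)$ belongs to $\mathcal P$ and equals $X_i(z)$ at $h=0$. Likewise, $h^{-1}\log\Phi(hz)$ belongs to $\mathcal P$ and equals $zA$ at $h=0$.

Exponentiating and multiplying, we obtain an element of $\mathcal P$ that equals $\log V_m$ at $h=1/m$ and equals $R$ at $h=0$. Part 1 of Proposition 3 gives

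$$
\sum_mc_m\log V_m\equiv R\pmod{z^{q+1}}. \tag{S3}
$$

**Step 2: logarithms from conjugations.** Let $V=e^M$, where the series $M$ has no constant term. The formula for the derivative of the exponential is

$$
V'V^{-1}=\frac{e^{\mathrm{ad}_M}-1}{\mathrm{ad}_M}(M').
$$

Each application of $\mathrm{ad}_M$ raises the order in $z$ by at least one, and $e^{\nu\,\mathrm{ad}_M}(Z)=V^\nu ZV^{-\nu}$. Inverting the formula and using Part 2 of Proposition 3 gives

$$
zM'\equiv\sum_\nu d_\nu\,V^\nu\,(zV'V^{-1})\,V^{-\nu}\pmod{z^{q+1}}.
$$

Apply this to each $V_m$ and combine it with (S3). We obtain

$$
Y(z)\equiv\sum_{m,\nu}c_md_\nu\,V_m^\nu\,(zV_m'V_m^{-1})\,V_m^{-\nu}\equiv\sum_{r=n}^qrR_rz^r\pmod{z^{q+1}}, \tag{S4}
$$

where the first relation is the definition of $Y$. In particular, $Y$ has no terms of order below $n$.

**Step 3: the generator.** Each block in Algorithm 1 equals $1$ at $\lambda=0$, so $\Psi_j$ is a deformation. The derivative of a block at $\lambda=0$ is

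$$
\beta\,V_m(\zeta)^\nu\,\{\zeta V_m'(\zeta)V_m(\zeta)^{-1}\}\,V_m(\zeta)^{-\nu}.
$$

By the product rule, $X_j(z)=\sum_sw_sY(\sigma sz)$. Now (S4) and Part 3 of Proposition 3 give

$$
X_j(z)\equiv\sum_{r=n}^qR_rz^r\equiv R(z)\pmod{z^{q+1}}.
$$

It follows that $G_{j+1}=G_je^{X_j}\equiv G_je^R=U\pmod{z^{q+1}}$.

**Step 4: size.** Every speed coefficient of $\Psi_j$ is either $0$ or one of the numbers $\beta$, and $|\beta|\le2\cdot4\cdot\theta^n/8=\theta^n$.

The earlier deformations have speed at most $1$, so the word $\Psi_i(1/m;z)$ has duration at most $2\ell(\Psi_i)$. Therefore

$$
|V_m|\le mL_j\le16q^4L_j,\qquad\ell(V_m)\le2m\ell_j\le32q^4\ell_j.
$$

There are at most $16q^4\cdot5q^2\cdot3q^2=240q^8$ blocks. Each contains $2|\nu|+2\le6q^2$ copies of $V_m^{\pm1}$, rescaled by a factor of modulus at most $\sigma$. Since $n^2\ge65536$,

$$
|\Psi_j|\le23040\,q^{14}L_j\le n^{30}L_j,\qquad\ell(\Psi_j)\le46080\,q^{14}\sigma\ell_j\le n^{34}\ell_j/\theta.
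$$

∎

### S.5 Proof of Theorem 1

The numbers $L_0=1+|G_0|$ and $\ell_0=1+\ell(G_0)$ are absolute constants. Choose $C\ge3$ so large that

$$
2^{C/4-280}\ge6\ell_0,\qquad L_0\le2^{C-1},\qquad L_0\sum_{j\ge0}n_j^{61-C/2}\le\frac12. \tag{S5}
$$

We argue by strong induction on $k$, for all methods and all admissible $t$ at once, and use the notation of Algorithm 2. If $k\le32$, then $J=0$ and the argument makes no recursive call.

**Step 1: the ideal product.** We have $G_0\equiv U\pmod{z^{n_0}}$ and $n_{j+1}=n_j^2$. Repeated use of Proposition 4 shows that $\Psi_j$ has speed at most $\theta_j^{n_j}=B_j\le1$, and that

$$
G_J\equiv U\pmod{z^{n_J}}.
$$

It also gives $L_{j+1}\le n_j^{31}L_j$ and $\ell_{j+1}\le n_j^{35}\ell_j/\theta_j$. Since $\prod_{i<j}n_i\le n_j$ and $\prod_{i<J}\theta_i\ge t^{1/2}$, we get

$$
|\Psi_j|\le L_0n_j^{61},\qquad\ell_J\le\ell_0n_J^{35}t^{-1/2}. \tag{S6}
$$

The definition of $J$ implies $n_J\le256k^2\le(2k)^8$. By the first condition in (S5) and the bound $t\le(2k)^{-C}$,

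$$
\ell_J\le\ell_0(2k)^{280}t^{-1/2}\le t^{-3/4}/6.
$$

Thus $\rho\equiv1/(6\ell_J)$ satisfies $t<t^{3/4}\le\rho\le1/6$.

**Step 2: error of the ideal product.** Since $\sqrt{n_j}=2^{4\cdot2^j}\ge2^{j+4}$, we have

$$
\mu_j\ge4\sqrt{n_j}. \tag{S7}
$$

In particular, $B_j\le t$ and $\sum_jB_j\le1$.

On the disc $|z|<\rho$, the word $G_0$ and the generators $X_j$ are holomorphic. By (S1) and Proposition 2,

$$
\|G_0(z)\|\le e^{1/6},\qquad\|X_j(z)\|\le B_j/2.
$$

Hence $\|G_J(z)\|\le e^{1/6}e^{1/2}<2$, and also $\|U(z)\|\le2$. The difference $G_J-U$ vanishes to order $n_J\ge8k$ at zero. The Schwarz lemma gives

$$
\|G_J(t)-U(t)\|\le4(t/\rho)^{n_J}\le4t^{n_J/4}\le4t^{2k}. \tag{S8}
$$

**Step 3: the recursive calls.** Fix $j<J$. Then $\mu_j\le n_j/4<2k$, so $2k/\mu_j>1$. Using (S7),

$$
k_j\le\frac{4k}{\mu_j}\le\frac{k}{\sqrt{n_j}}<k. \tag{S9}
$$

Because $t\le\rho$, Proposition 2 shows that $\widetilde\Phi_j(y)\equiv\Psi_j(y/B_j;t)$ is a method, with $X_j(t)=B_j\widetilde\Phi_j'(0)$. Its step size is admissible, since

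$$
B_j\le t\le(2k)^{-C}\le(2k_j)^{-C}.
$$

By the induction hypothesis, $W_j$ is a product of at most $(2k_j)^C$ factors $\widetilde\Phi_j(y)^{\pm1}$, with real $y\in(-1,1)$, and

$$
\|W_j-e^{X_j(t)}\|\le B_j^{k_j}\le t^{2k}. \tag{S10}
$$

Each such factor is a product of $|\Psi_j|$ evaluations of $\Phi^{\pm1}$. Their arguments are real, and lie in $(-1,1)$ by (S2). The arguments in $G_0(t)$ also lie in $(-1,1)$. None of these arguments depends on $\Phi$.

**Step 4: total error.** We have $J\le k$ and $Jt^{2k}\le1$. Expanding the product and using (S10),

$$
\|G_0(t)W_0\cdots W_{J-1}-G_J(t)\|\le e^{1/6}e^{1/2}\{(1+t^{2k})^J-1\}\le4kt^{2k}.
$$

Together with (S8), the total error is at most $(4+4k)t^{2k}$. This is at most $t^k$, because $t^k\le(2k)^{-3}\le1/(8k)$.

**Step 5: total length.** By (S6), (S9) and (S5), the number of evaluations of $\Phi^{\pm1}$ is at most

$$
|G_0|+\sum_{j<J}|\Psi_j|(2k_j)^C\le L_0+(2k)^CL_0\sum_{j\ge0}n_j^{61-C/2}\le(2k)^C.
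$$

This closes the induction. ∎

### S.6 Proof of Theorem 2

Define

$$
\Phi(z)\equiv\prod_{\gamma=1}^\Gamma\exp\{-\mathrm izH_\gamma/(3\Lambda)\}.
$$

On $\mathbb D$ we have $\|\Phi(z)-1\|\le e^{1/3}-1<1/2$, so $\Phi$ is a method. Moreover, $e^{-\mathrm iTH}=\exp\{3\tau\Phi'(0)\}$. For real $a\in(-1,1)$, both $\Phi(a)$ and its inverse are unitary products of $\Gamma$ exponentials, with coefficients of modulus at most $1/(3\Lambda)$. Choose

$$
k\equiv1+\lceil\log_2(2+3\tau/\varepsilon)\rceil,\qquad r\equiv\lceil3\tau(2k)^C\rceil,\qquad t\equiv3\tau/r.
$$

Then $t\le(2k)^{-C}\le1/2$. Let $W$ be the product given by Theorem 1. Both $W$ and $\exp\{t\Phi'(0)\}$ are unitary, so

$$
\|W^r-e^{-\mathrm iTH}\|\le rt^k=3\tau t^{k-1}\le3\tau\,2^{-(k-1)}\le\varepsilon.
$$

The number of exponentials in $W^r$ is at most $\Gamma r(2k)^C\le\Gamma(1+3\tau)(2k)^{2C}$. Finally, $2k\le4+2\log_2(2+3\tau/\varepsilon)$. ∎

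### S.7 Proof of Theorem 3

All series in this proof are formal.

**Step 1: signed power sums.** For any reals $u_1,\dots,u_q$, there are reals $s_1,\dots,s_q$ and $s_1',\dots,s_q'$ such that

$$
\sum_{i=1}^qs_i^r-\sum_{i=1}^q(s_i')^r=u_r,\qquad1\le r\le q. \tag{S11}
$$

Indeed, the map sending $(s_1,\dots,s_q)$ to its first $q$ power sums has a nonzero Vandermonde Jacobian at $(1,\dots,q)$. By the inverse function theorem, (S11) is solvable with $s_i'=i$ and right-hand sides $u_r/K^r$, once $K$ is large. Multiplying all nodes by $K$ proves the claim.

**Step 2: the error as a sum of logarithms.** Let $G$ be a word with $G\equiv U\pmod{z^n}$, where $n\ge2$. Fix an integer $\kappa\ge2$, and put $q\equiv\kappa n$. For $m=1,\dots,q$, define

$$
V_m(z)\equiv G(z)^{-1}G(z/m)^m.
$$

Then $V_m\equiv1\pmod{z^n}$ and $|V_m|\le(q+1)|G|$.

As in Step 1 of Section S.4, the coefficient of $z^r$ in $\log V_m$ is a polynomial in $1/m$ of degree at most $r$. Its value at zero is the corresponding coefficient of $\log(G^{-1}U)$. Lagrange interpolation therefore gives real weights $c_1,\dots,c_q$ with

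$$
\log(G^{-1}U)\equiv\sum_{m=1}^qc_m\log V_m\pmod{z^q}.
$$

For each $m$, apply (S11) with $u_1=\dots=u_q=c_m/D_\kappa$, obtaining nodes $s_{m,i}$ and $s_{m,i}'$. List the $2q^2$ words $V_m(s_{m,i}z)$ and $V_m(s_{m,i}'z)^{-1}$ as $T_1,\dots,T_{2q^2}$. Each is congruent to $1$ modulo $z^n$, and

$$
D_\kappa\sum_l\log T_l\equiv\log(G^{-1}U)\pmod{z^q}. \tag{S12}
$$

**Step 3: exponentiating the sum.** Consider

$$
\Theta(y)\equiv\prod_l\exp(y\log T_l)
$$

as a series in $y$ whose coefficients are series in $z$. Let $P(y)$ be the word $F_\kappa$ of Proposition 1, with $\Theta$ in place of $\Phi$. Then

$$
P(y)\equiv\exp\Big(D_\kappa y\sum_l\log T_l\Big)\pmod{y^\kappa}.
$$

On both sides, the coefficient of $y^r$ is divisible by $z^{rn}$. We may therefore set $y=1$, and the two sides agree modulo $z^{\kappa n}$. By (S12),

$$
G\,P(1)\equiv U\pmod{z^{\kappa n}}.
$$

The coefficients of $F_\kappa$ are positive integers. For such an integer $a$, we have $\Theta(a)=\prod_lT_l^a$, which is a word in $\Phi$. Thus $G\,P(1)$ is a word, and its length is at most

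$$
\{1+2^{\kappa^2}\cdot2q^2(q+1)\}\,|G|\le2^{\kappa^2+3}q^3\,|G|.
$$

**Step 4: iteration.** Take $\kappa\equiv\lceil\sqrt{\log_2p}\,\rceil\ge2$. Start with $G=\Phi$ and $n=2$, and repeat Steps 2 and 3 until $n\ge p+1$. In every round $q\le\kappa p$, so the length grows by a factor $p^{O(1)}$. There are at most $\lceil\log p/\log\kappa\rceil=O(\log p/\log\log p)$ rounds. The final length is $\exp\{O(\log^2p/\log\log p)\}$. ∎

## References

Berry, D. W., Ahokas, G., Cleve, R., and Sanders, B. C. (2007). Efficient quantum algorithms for simulating sparse Hamiltonians. *Communications in Mathematical Physics*, 270.

Berry, D. W., Childs, A. M., Cleve, R., Kothari, R., and Somma, R. D. (2014). Exponential improvement in precision for simulating sparse Hamiltonians. *Proceedings of STOC*.

Berry, D. W., Childs, A. M., Cleve, R., Kothari, R., and Somma, R. D. (2015). Simulating Hamiltonian dynamics with a truncated Taylor series. *Physical Review Letters*, 114.

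Blanes, S., Casas, F., and Murua, A. (2024). Splitting methods for differential equations. *Acta Numerica*, 33.

Blanes, S., Casas, F., and Ros, J. (1999). Extrapolation of symplectic integrators. *Celestial Mechanics and Dynamical Astronomy*, 75.

Childs, A. M., Su, Y., Tran, M. C., Wiebe, N., and Zhu, S. (2021). Theory of Trotter error with commutator scaling. *Physical Review X*, 11.

Childs, A. M. and Wiebe, N. (2012). Hamiltonian simulation using linear combinations of unitary operations. *Quantum Information and Computation*, 12.

Creutz, M. and Gocksch, A. (1989). Higher-order hybrid Monte Carlo algorithms. *Physical Review Letters*, 63.

Dawson, C. M. and Nielsen, M. A. (2006). The Solovay–Kitaev algorithm. *Quantum Information and Computation*, 6.

Fer, F. (1958). Résolution de l'équation matricielle $\dot U=pU$ par produit infini d'exponentielles matricielles. *Bulletin de la Classe des Sciences, Académie Royale de Belgique*, 44.

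Hairer, E., Lubich, C., and Wanner, G. (2006). *Geometric Numerical Integration*, second edition. Springer.

Jetter, K., Stöckler, J., and Ward, J. D. (1999). Error estimates for scattered data interpolation on spheres. *Mathematics of Computation*, 68.

Lloyd, S. (1996). Universal quantum simulators. *Science*, 273.

Low, G. H. and Chuang, I. L. (2017). Optimal Hamiltonian simulation by quantum signal processing. *Physical Review Letters*, 118.

Low, G. H., Kliuchnikov, V., and Wiebe, N. (2019). Well-conditioned multiproduct Hamiltonian simulation. arXiv:1907.11679.

Sheng, Q. (1989). Solving linear partial differential equations by exponential splitting. *IMA Journal of Numerical Analysis*, 9.

Stetter, H. J. (1978). The defect correction principle and discretization methods. *Numerische Mathematik*, 29.

Suzuki, M. (1990). Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations. *Physics Letters A*, 146.

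Suzuki, M. (1991). General theory of fractal path integrals with applications to many-body theories and statistical physics. *Journal of Mathematical Physics*, 32.

Trotter, H. F. (1959). On the product of semi-groups of operators. *Proceedings of the American Mathematical Society*, 10.

Watson, J. D. and Watkins, J. (2025). Exponentially reduced circuit depths using Trotter error mitigation. *PRX Quantum*, 6.

Yoshida, H. (1990). Construction of higher order symplectic integrators. *Physics Letters A*, 150.
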